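# The analytic first integrals of the Euler equations of an ideal fluid

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the polynomial and real-analytic conserved quantities of the incompressible Euler equations on a closed Riemannian manifold of any dimension $n\ge2$. Each is a function of the energy, the momenta of Killing fields, and either the helicity ($n$ odd) or the moments of vorticity ($n$ even). We assume neither locality, nor regularity of integral kernels, nor invariance under diffeomorphisms. In particular, the Euler equations are not integrable by such integrals, for any metric.

## 1. Introduction

Let $(M,g)$ be a closed, connected, oriented, smooth Riemannian manifold of dimension $n\ge2$, with volume form $\mu$. Let $\mathfrak g$ be the Fréchet space of smooth divergence-free vector fields, and let $P$ be the $L^2$-orthogonal projection onto it. The Euler equations are
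$$\dot u=B(u):=-P\nabla_uu .$$
We identify vector fields with 1-forms and write $\omega=du$. The **classical integrals** [AK] are:

* the energy $E=\frac12\int|u|^2\mu$;
* the momenta $J_a=\int g(K_a,u)\,\mu$, where $(K_a)$ is a basis of the Killing fields;
* the Casimirs: for $n=2\nu+1$, the helicity $C=\int u\wedge\omega^\nu$; for $n=2\nu$, the moments $C_j=\int\rho^j\mu$ with $j\ge2$, where $\rho=\omega^\nu/\mu$.

A **first integral** is a functional $F$ with $DF(u)B(u)=0$. A **polynomial** on $\mathfrak g$ is a finite sum of terms $F_k(u,\dots,u)$, with $F_k$ continuous and $k$-linear. The kernel of $F_k$ may be any distribution on $M^k$. Thus polynomials may involve derivatives of any order, the pressure, the Biot–Savart operator, or multiple linking integrals.

**Theorem 1.** *Every polynomial first integral of the Euler equations is a polynomial in the classical integrals. The classical integrals are algebraically independent.*

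Let $\mathcal U\subset\mathfrak g$ be open and star-shaped about $0$. Call $F:\mathcal U\to\mathbb R$ **analytic** if it is real-analytic on each finite-dimensional subspace and its Taylor terms at $0$ are continuous. This includes every real-analytic function on a ball about $0$ in a Sobolev or Hölder space.

**Theorem 2.** *An analytic first integral takes equal values at any two points of $\mathcal U$ at which all classical integrals agree. In particular, on each coadjoint orbit it is a function of the energy and the finitely many momenta. If $M$ has no Killing fields, it is a function of the energy alone on each orbit.*

This is an analogue for fluids of the non-integrability theorems of Bruns and Poincaré. We record two consequences.

**Corollary 3.** *In every dimension, each analytic function on $\Omega^1(M)/d\Omega^0(M)$ that is invariant under volume-preserving diffeomorphisms is a function of $C$ ($n$ odd) or of the $C_j$ ($n$ even).*

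**Corollary 4.** *Let $F$ be a polynomial that is bounded below and satisfies $\frac d{dt}F\le c(1+|F|)$ along all smooth solutions of the Navier–Stokes equations with a fixed viscosity. Then the top-degree part of $F$ is a polynomial in the classical integrals.*

### Earlier work

Olver [O] conjectured in 1982 that the Euler equations have no conservation laws beyond the classical ones, and so are not completely integrable; see also [S2]. The general results known to us concern two special classes of integrals.

*Casimirs.* Izosimov, Khesin and Mousavi [IKM] classified generic coadjoint orbits on surfaces by measured Reeb graphs and circulations; see also [IK]. In dimension three, Enciso, Peralta-Salas and Torres de Lizaur [EPT] and Khesin, Peralta-Salas and Yang [KPY] proved that a $C^1$ invariant of exact vorticity fields whose derivative has a regular kernel is a function of helicity. These results assume invariance under the whole diffeomorphism group. They do not cover quantities, such as the energy, that are conserved only by the Euler flow.

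*Local conservation laws.* In flat three-dimensional space, Serre [S1] classified conserved densities of first order, and Cheviakov and Oberlack [CO] treated multipliers through second order. Shevyakov [Sh] recently classified the local conservation laws of all finite orders. His theorem allows non-polynomial densities and explicit time dependence, which we do not treat.

Theorems 1 and 2 remove both locality and diffeomorphism invariance, and they hold for every dimension and metric. To our knowledge they are new even for the flat tori $\mathbb T^2$ and $\mathbb T^3$. Some regularity of $F$ must be assumed, since the invariants of [IKM] are conserved and carry more information than the moments $C_j$.

### Method

The gradient $X$ of a first integral of degree $k$ has degree $k-1$ and solves the adjoint linearized Euler equation. Mark a point $x$, and work modulo all space and time derivatives of $u$ at $x$. Then $dX(x)$ is itself conserved. This gives an induction on the degree, with any number of marked points.

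The induction requires expansions in powers of the derivatives of $u$ at the marked points. The time derivatives are nonlocal, because of the pressure. We show that they nevertheless behave like independent variables, using a theorem of Ananyan and Hochster from their proof of Stillman's conjecture (§§2–3). What remains is a computation with symbols (§§4–6). It uses the two characteristic families of the Euler system, vortical and harmonic, which also underlie [Sh].

## 2. Independent variables

We allow complex coefficients throughout. Write $\operatorname{Def}X=\frac12L_Xg$, so that $\nabla X=\operatorname{Def}X+\frac12dX$. A local vector field is **harmonic** if it is closed and divergence-free.

For a polynomial map $F$ on $\mathfrak g$, put
$$\partial_tF(u)=DF(u)B(u).$$
This is a derivation that raises the degree by one. For example, $\partial_t^ju$ is a polynomial map $\mathfrak g\to\mathfrak g$ of degree $j+1$.

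For $x\in M$ and $l\ge0$, define two spaces of linear functionals on $\mathfrak g$:

* $\mathcal V_l(x)$ is spanned by the components of $\nabla^l\omega(x)$, symmetrized in the $l$ derivative indices;
* $\mathcal H_l(x)$ is spanned by the components of the totally symmetric trace-free part of $\nabla^lu(x)$.

These form vector bundles, trivialized locally by an orthonormal frame. A homogeneous divergence-free polynomial field on $\mathbb R^n$ is determined by its curl and its symmetric trace-free part, and these can be prescribed independently. Also, any divergence-free jet is attained by an element of $\mathfrak g$ supported near the point. Hence
$$\bigoplus_l\mathcal V_l(x)\ \oplus\ \bigoplus_l\mathcal H_l(x)\tag{2.1}$$
is the space of all linear functionals depending on a finite jet of $u$ at $x$. By local solvability of the Laplace equation, the first summand is exactly the annihilator of the jets of harmonic fields.

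The **vorticity variables** at $x$ are the elements of bases of the $\mathcal V_l(x)$. The **harmonic variables** are the polynomials $\partial_t^jh$, where $j\ge0$ and $h$ runs over bases of the $\mathcal H_l(x)$. In both cases $l$ is called the **order** of the variable.

Since $\partial_t\omega=-L_u\omega$, the polynomials in the variables, with coefficients smooth in $x$, form an algebra closed under $\nabla$ and $\partial_t$. Both operators preserve the ideal generated by all variables, and also the ideal generated by the vorticity variables.

**Lemma 2.1.** *Let $A\subset M$ be finite.*

*(a) Every Killing field on $M\setminus A$ extends to $M$.*

*(b) A Killing field orthogonal to all elements of $\mathfrak g$ that vanish near $A$ is zero.*

*Proof.* (a) The pair $(K,dK)$ is parallel for a smooth connection on $TM\oplus\Lambda^2T^*M$. On a punctured ball it is bounded, by radial parallel transport, and so has bounded derivatives. Since $n\ge2$, it extends continuously. The extension is parallel and smooth.

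(b) By de Rham's theorem, $K$ is exact on $M\setminus A$. It is therefore closed on $M$ with zero periods. Being exact and divergence-free, it vanishes. ∎

**Proposition 2.2.** *Let $x_1,\dots,x_r$ be distinct points. Any finite list of distinct variables at these points and classical integrals restricts to a regular sequence in $\mathbb C[W]$, for some finite-dimensional subspace $W\subset\mathfrak g$.*

*Proof.* We use the following theorem of Ananyan and Hochster [AH], as stated in [ESS, §1.3].

> Given finitely many positive degrees, there is an integer $s$ with this property. Complex forms of those degrees, in any number of variables, are a regular sequence unless some nontrivial linear combination of forms of equal degree is a sum of at most $s$ products of two forms of positive degree.

The linear members of our list are linearly independent, by (2.1) and Lemma 2.1(b). They remain so on some finite-dimensional subspace. For the other members we prove the following.

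*Claim.* If $f$ is a nontrivial combination of members of degree $d\ge2$, then for every $q$ there is a $q$-dimensional subspace on whose complexification $f$ has no critical point other than $0$.

The claim suffices. If $q>2s$, a sum of $s$ products has a nonzero critical point on any $q$-dimensional complex space, namely a common zero of the factors. The conclusion of the claim is open in the coefficients of $f$, which range over a compact projective space. So finitely many subspaces serve all $f$, and we take $W$ to contain them.

To prove the claim, write
$$f=\partial_t^{d-1}\ell+aC_*+a'E,\qquad \ell=\sum_i\ell_i,\quad \ell_i\in\bigoplus_l\mathcal H_l(x_i).$$
Here $C_*$ is the Casimir of degree $d$, if there is one, and $a'=0$ unless $d=2$. We have $\ell=\langle Y,\cdot\rangle$ for a divergence-free distribution $Y$ that is smooth away from the $x_i$. Then
$$\partial_t\ell=\langle\Sigma,u\otimes u\rangle,\qquad\Sigma=\operatorname{Def}Y.$$

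Suppose $\Sigma=0$ away from the $x_i$. By Lemma 2.1, $Y$ is supported at the $x_i$. Being divergence-free, it annihilates gradients. So each $\ell_i$ annihilates harmonic jets, and $\ell=0$. We may therefore choose a point $x_0\ne x_1,\dots,x_r$, with $\Sigma(x_0)\ne0$ if $\ell\ne0$.

Take coordinates near $x_0$ in which $g(x_0)$ is Euclidean. Let $v(\theta)$ be a divergence-free trigonometric polynomial of mean zero on $\mathbb T^n$. Let $\chi_1,\dots,\chi_q\ge0$ be nonzero bump functions with disjoint supports near $x_0$. Put
$$\chi=\sum y_i\chi_i,\qquad u_\lambda=P\big(\chi(x)\,v(\lambda x)\big).$$

The operator $P$ is pseudodifferential of order zero. For $k\ne0$ it sends $b(x)e^{i\lambda k\cdot x}$ to $b_\lambda(x)e^{i\lambda k\cdot x}+O(\lambda^{-\infty})$, where $b_\lambda$ converges in $C^\infty$ to the orthogonal projection of $b$ onto $\ker k$. By induction on $j$, the value of $\lambda^{-j}\partial_t^ju$ at $u_\lambda$ is a finite sum of such waves with convergent amplitudes, plus a term tending to zero in $C^\infty(M)$. The limiting profile is $\chi^{j+1}v_j(x,\theta)$. Here $v_j(x,\cdot)$ is the $j$-th time derivative of the Euler flow on $\mathbb T^n$ with the constant metric $g(x)$, starting from the projection of $v$. These profiles all have mean zero.

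Consequently, for a suitable exponent $e$ and a continuous function $\phi$ independent of $\chi$,
$$\lambda^{-e}f(u_\lambda)\longrightarrow\sum_iy_i^d\int\chi_i^d\,\phi\,\mu.\tag{2.2}$$
We check that $v$ can be chosen with $\phi(x_0)\ne0$. A bar denotes the mean over $\mathbb T^n$.

*Case $a\ne0$.* Take $e\ge d-1$ to be the number of derivatives in $C_*$. The other terms are $O(\lambda^{d-2})$, so $\phi(x_0)$ is a nonzero multiple of $C_*(v)$. On $\mathbb T^n$ the functional $C_*$ is not identically zero and does not depend on the mean flow. So a suitable $v$ exists.

*Case $a=0$, $d=2$.* Take $e=0$. Then $\phi(x_0)=(\Sigma+\frac12a'g)(x_0):\overline{v\otimes v}$. The first factor is nonzero, since $\Sigma$ is trace-free. A suitable shear flow works.

*Case $a=0$, $d\ge3$.* Take $e=d-2$. Then $\phi(x_0)=\partial_t^{d-2}Q(v)$, where $Q(v)=\Sigma(x_0):\overline{v\otimes v}$. As $\Sigma(x_0)$ is nonzero and trace-free, we can choose the axes so that $\Sigma_{11}\ne\Sigma_{22}$.

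Suppose $\partial_t^{d-2}Q$ vanished identically. Then $Q$ would be polynomial in time along every smooth mean-zero flow in the $(\theta_1,\theta_2)$-plane. Such flows are global, and $Q$ is bounded by a multiple of the energy. So $Q$ would be conserved. Now take the stream function $\cos\theta_1+\cos\theta_2+\cos(\theta_1+\theta_2)$. The initial time derivative of its vorticity is
$$\pm(\sin\theta_1-\sin\theta_2)\sin(\theta_1+\theta_2).$$
Energy therefore passes between the first two modes at a nonzero rate, while the rate for the third mode is zero. So $\partial_tQ$ is a nonzero multiple of $\Sigma_{11}-\Sigma_{22}$, a contradiction.

With the bumps close to $x_0$, all coefficients in (2.2) are nonzero. The limit has no nonzero critical point, so the same holds for $f(u_\lambda)$ when $\lambda$ is large. ∎

In particular, the classical integrals are algebraically independent. Let $\mathcal C$ be the algebra they generate.

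## 3. The induction

### 3.1. Marked points

For an open set $N\subset M^r$, let $\mathcal P(N)$ be the space of polynomial maps $\mathfrak g\to\mathcal D'(N)$ whose multilinear forms satisfy
$$|\langle F(u_1,\dots,u_k),\varphi\rangle|\le c_K\|\varphi\|_{C^s}\prod_i\|u_i\|_{C^s},\qquad \operatorname{supp}\varphi\subset K,\tag{3.1}$$
for all compact $K\subset N$, with an exponent $s$ independent of $K$. Let $\mathcal S(N)\subset\mathcal P(N)$ consist of the finite sums of elements of $\mathcal C$ multiplied by distributions of finite order.

Let $M^{[r]}$ be the space of $r$-tuples $\mathbf x=(x_1,\dots,x_r)$ of distinct points, and let $\mathfrak a$ be the ideal generated by the variables at $x_1,\dots,x_r$. Thus $\mathfrak a\mathcal P$ consists of the finite sums $\sum c\,\partial_t^j\ell$, where $c\in\mathcal P$ and $\ell$ is a smooth section of some $\mathcal V_l$ or $\mathcal H_l$, evaluated at some $x_i$. We write $\equiv$ for congruence modulo $\mathfrak a\mathcal P$.

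**Theorem 3.1.** *Let $r\ge0$, let $N\subset M^{[r]}$ be open, and let $F\in\mathcal P(N)$ be homogeneous of degree $k$. If $\partial_tF\equiv0$, then $F$ is congruent to an element of $\mathcal S(N)$.*

Theorem 1 is the case $r=0$.

### 3.2. Expansions

A finite list of variables will always consist of frames of finitely many of the bundles $\mathcal V_l$ and $\partial_t^j\mathcal H_l$. The ideal it generates is then independent of the frames.

**Lemma 3.2.** *Fix $k$ and a finite list $z$ of variables and classical integrals. Each point of $M^{[r]}$ has a neighbourhood $N_0$ on which there is a graded $C^\infty$-submodule $\mathcal P^0\subset\mathcal P$, containing the elements of degree zero, with the following properties.*

1. *Every $F$ of degree at most $k$ has a unique expansion $F=\sum_\gamma z^\gamma F_\gamma$ with $F_\gamma\in\mathcal P^0$ and terms of degree at most $k$.*
2. *The maps $F\mapsto F_\gamma$ are $C^\infty$-linear, are defined on all open subsets of $N_0$, and commute with restriction.*
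3. *If $F$ has exponent $s$ in (3.1), then $F_\gamma(u)$ is a distribution of order at most $s$. The exponent of $F_\gamma$ is bounded in terms of $s$, $k$ and $z$.*

*The same holds on open subsets of $N_0\times M$. There the maps commute with differential operators in the last variable.*

*Proof.* Take $W$ from Proposition 2.2 at the given point. Let $H\subset\mathbb C[W]$ be a graded complement of the ideal $(z|_W)$. Since $z|_W$ is a homogeneous regular sequence, multiplication $\mathbb C[z]\otimes H\to\mathbb C[W]$ is bijective. In degrees at most $k$ it stays bijective for nearby $\mathbf x$, with smooth inverse.

Write $u=w+u'$ with $w\in W$ and $u'\perp W$. Then $\mathcal P=\mathbb C[W]\otimes\mathcal P'$, where $\mathcal P'$ consists of the elements depending only on $u'$. Put $\mathcal P^0=H\otimes\mathcal P'$.

Each $z_i(w+u')$ equals $z_i(w)$ plus terms of lower degree in $w$. So, in total degree at most $k$, the map $\mathbb C[z]\otimes\mathcal P^0\to\mathcal P$ is triangular with invertible diagonal blocks. Its inverse evaluates the multilinear forms of $F$ on $u'$ and on basis vectors of $W$, and multiplies the results by polynomials in $u$ that are smooth in $\mathbf x$. These polynomials are built from the $z_i$ and the coordinates of $w$. All the assertions follow. ∎

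This gives a **membership criterion**. Consider a submodule generated by a frame-independent family of monomials. Then $F$ lies in it if and only if, for some finite list $z$, the local expansions of $F$ contain only multiples of those monomials. The same is then true for every larger list. Necessity follows from uniqueness of expansions. Sufficiency follows by a partition of unity, since property 3 keeps the exponents bounded.

### 3.3. Reduction to a local statement

For $F\in\mathcal P(N)$, define $\operatorname{grad}F$ by $\langle\operatorname{grad}F(u),v\rangle=DF(u)Pv$. By the kernel theorem, this is a divergence-free vector field in a new variable $x\in M$, with components in $\mathcal P(N\times M)$. From now on $\nabla$, $d$, $\operatorname{div}$, $\operatorname{Def}$ and $P$ act in $x$. Put
$$\mathcal AX=\partial_tX+2P(i_u\operatorname{Def}X).$$
Integration by parts and the Leibniz rule give
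$$\operatorname{grad}\partial_tF=\mathcal A\operatorname{grad}F,\qquad \mathcal A(cX)=(\partial_tc)X+c\,\mathcal AX\quad(c\in\mathcal P(N)).\tag{3.2}$$

Let $I$ range over the energy and the Casimirs. We have $\operatorname{grad}E=u$ and, up to nonzero constants,
$$i_{\operatorname{grad}C}\,\mu=\omega^\nu,\qquad i_{\operatorname{grad}C_j}\,\mu=\rho^{j-2}d\rho\wedge\omega^{\nu-1}.$$

**Proposition 3.3.** *Assume Theorem 3.1 in all degrees less than $k$. Let $U\subset M$ be a coordinate ball, and let*
$$\Omega=\{(\mathbf x,x)\in N\times U:\ x\ne x_1,\dots,x_r\}.$$
*Let $X$ be a vector field with components in $\mathcal P(\Omega)$, homogeneous of degree $k-1$, such that*
$$\operatorname{div}X\equiv0,\qquad d(\partial_tX+2i_u\operatorname{Def}X)\equiv0.\tag{3.3}$$
*Then there are unique $c_I\in\mathcal S(N)$, finitely many nonzero, with $\operatorname{Def}\big(X-\sum_Ic_I\operatorname{grad}I\big)\equiv0$.*

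We prove this in §6.

*Proof of Theorem 3.1.* We use induction on $k$, for all $r$ and $N$ at once. The case $k=0$ is trivial. Let $k\ge1$, and write $\partial_tF=\sum_\alpha c_\alpha\partial_t^{j_\alpha}\ell_\alpha$. Set
$$X=\operatorname{grad}F-\sum_\alpha\sum_{i<j_\alpha}(-1)^i(\partial_t^ic_\alpha)\operatorname{grad}\big(\partial_t^{j_\alpha-1-i}\ell_\alpha\big).$$
The products make sense because the gradients of the variables depend smoothly on $\mathbf x$ as distributions in $x$. Euler's identity for homogeneous polynomials and (3.2) give
$$\langle X,u\rangle\equiv kF,\qquad \mathcal AX\equiv\sum_\alpha(-1)^{j_\alpha}(\partial_t^{j_\alpha}c_\alpha)\operatorname{grad}\ell_\alpha.\tag{3.4}$$

Let $\Delta\subset N\times M$ be the union of the disjoint diagonals $\{x=x_i\}$. Each $d\operatorname{grad}\ell_\alpha$ is supported on $\Delta$, so (3.3) holds off $\Delta$. Cover $M$ by finitely many balls and apply Proposition 3.3. By uniqueness and connectedness, the $c_I$ are the same for all the balls. Put $X'=X-\sum c_I\operatorname{grad}I$. Then $\mathcal AX'=\mathcal AX$.

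The finitely many congruences $\operatorname{Def}X'\equiv0$ use a finite list $z$ of variables at $x_1,\dots,x_r$. Expand $X'$ in $z$ locally on $N$, keep the terms with $\gamma=0$, and patch them by a partition of unity on $N$. By Lemma 3.2, the result $X''$ is divergence-free, satisfies $X''\equiv X'$, and has $\operatorname{Def}X''=0$ exactly off $\Delta$.

Fix $\mathbf x^0\in N$, and let $M_\varepsilon$ be the complement of the closed $\varepsilon$-balls about its points. The spaces of Killing fields on the connected sets $M_\varepsilon$ are finite-dimensional and shrink as $\varepsilon\to0$, so they stabilize. By Lemma 2.1(a), for small $\varepsilon$ they are spanned by the $K_a$. Thus $X''=\sum b_aK_a$ for $\mathbf x$ near $\mathbf x^0$ and $x\in M_\varepsilon$. The coefficients agree on overlaps, and we obtain
$$X''=\sum_ab_aK_a+Q,\qquad b_a\in\mathcal P(N),\qquad\operatorname{supp}Q\subset\Delta .$$

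Pair the second congruence in (3.4) with a field $v\in\mathfrak g$ vanishing near the points of $\mathbf x^0$. Near $\mathbf x^0$ this gives $\sum_a(\partial_tb_a)J_a(v)\equiv0$. By Lemma 2.1(b), the numbers $J_a(v)$ are arbitrary. These local congruences come from a single global one, so they patch to give $\partial_tb_a\equiv0$ on $N$. By induction, $b_a$ is congruent to an element of $\mathcal S(N)$.

Finally, $Q$ has finite order and is supported on $\Delta$. By [H, Theorem 2.3.5], $\langle Q,v\rangle$ is a finite combination of jets of $v$ at the $x_i$, with coefficients in $\mathcal P(N)$. Hence $\langle Q,u\rangle\equiv0$, and
$$kF\equiv\sum_I(\deg I)\,c_I\,I+\sum_ab_aJ_a .$$
The right side is congruent to an element of $\mathcal S(N)$. ∎

## 4. Leading forms and symbols

Fix $\Omega$ as in Proposition 3.3 and an orthonormal frame on $U$. Let $\mathfrak m$ be the ideal generated by the variables at $x$, and $\mathfrak v$ the ideal generated by the vorticity variables at $x$. Put
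$$\mathcal B=\mathcal P(\Omega)/\mathfrak a\mathcal P(\Omega),\qquad \mathcal B'=\mathcal B/\mathfrak v\mathcal B,\qquad\bar{\mathcal B}=\mathcal B/\mathfrak m\mathcal B.$$
The operators $\nabla$ and $\partial_t$ act on all three. By Lemma 3.2, $\mathcal S=\mathcal S(\Omega)$ embeds in each of them. Since $\Omega\subset M^{[r+1]}$, the induction hypothesis says:
$$c\in\bar{\mathcal B},\quad\deg c<k,\quad\partial_tc=0\quad\Longrightarrow\quad c\in\mathcal S.\tag{4.1}$$
The fibres of $\Omega\to N$ are connected. So if $c\in\mathcal S$ and $\nabla c=0$, then $c\in\mathcal S(N)$.

**Forms.** A monomial in the variables at $x$ has **type** $(m,b)$ if it has $m\ge1$ factors, of which $b$ are vorticity variables. Its **order** is the sum of the orders of its factors. We order types lexicographically. Let $\mathcal B^{\mathbf t}\subset\mathcal B$ be generated by the monomials of type at least $\mathbf t$.

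A **form** of type $\mathbf t$ is a formal combination of monomials of that type, with coefficients in $\bar{\mathcal B}$. By uniqueness of expansions, the quotient of $\mathcal B^{\mathbf t}$ by the next step of the filtration is the space of forms of type $\mathbf t$. So each element of $\mathcal B^{\mathbf t}$ has a **leading form** of type $\mathbf t$, possibly zero. Likewise $\mathfrak m^m\mathcal B'/\mathfrak m^{m+1}\mathcal B'$ is the space of forms of type $(m,0)$. Both $\nabla$ and $\partial_t$ preserve these filtrations, and so act on forms.

**Symbols.** Extend the scalar product bilinearly to $\mathbb C^n$, and let $\Gamma=\{\xi:\xi\cdot\xi=0\}$.

* The symbol of a harmonic variable is its formal Euclidean value at the origin on $u=\xi e^{\xi\cdot x+\tau t}$, with $\xi\in\Gamma$. In order $l$, these symbols form a basis of the polynomial functions on $\Gamma\times\mathbb C$ that are homogeneous of degree $l+1$ in $\xi$.
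* The symbol of a vorticity variable is its value on $\omega=(\xi\wedge a)e^{\xi\cdot x}$, with $\xi,a\in\mathbb C^n$. By exactness of the Koszul complex, in order $l$ these form a basis of the polynomials that are linear in $a$, homogeneous of degree $l+1$ in $\xi$, and zero at $a=\xi$.

A monomial of type $(m,b)$ has $m-b$ harmonic arguments $(\xi_i,\tau_i)$ and $b$ vorticity arguments $(\xi_i,a_i)$. Its symbol is the product of the symbols of its factors, summed over all assignments of arguments to factors of the same kind. The **order-$L$ symbol** of a form is the symbol of its part of order $L$, and determines that part. We always write $\xi=\sum_i\xi_i$.

Three rules follow from the definitions.

**(R1)** If a form has order at most $L$, its covariant derivative has order at most $L+1$. The corresponding symbol is obtained by tensoring with $\xi$. In particular, $\nabla$ raises the order of a nonzero form by exactly one.

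**(R2)** On symbols of each order, $\partial_t$ acts as
$$T=\partial_t+\sum_i\tau_i,$$
where the first term acts on the coefficients. If there is a harmonic argument $i$ such that $T\phi$ is independent of $\tau_i$, then $\phi=0$. To see this, look at the highest power of $\tau_i$ in $\phi$. In particular, $\partial_t$ is injective on forms with $b<m$.

**(R3)** If $b\ge1$ and $\Phi$ is a nonzero vector-valued form of order $L$, then $d\Phi$ or $\operatorname{div}\Phi$ has order $L+1$. Otherwise its top symbol would satisfy $(\xi\cdot\xi)\hat\Phi=0$, whereas $\xi\cdot\xi\ne0$ on a dense set.

Fix a type $\mathbf t$. Let $\mathcal G_L$ be the direct sum of $\mathcal S$ and the space of elements of $\mathcal B^{\mathbf t}$ whose leading form has order at most $L$. Forms and symbols of elements of $\mathcal G_L$ refer to the second summand. We use the same notation in $\mathcal B'$ when $\mathbf t=(m,0)$.

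**Lemma 4.1.** *Let $X$ be any homogeneous vector field with components in $\mathcal B$ or $\mathcal B'$, and suppose $\nabla X\in\mathcal G_L$. Then the order-$L$ symbol of $\nabla X$ has the form $\xi\otimes\hat X$ wherever $\xi\ne0$. If this symbol is symmetric and trace-free, it equals*
$$\sigma\,\xi\otimes\xi,\qquad\text{with }(\xi\cdot\xi)\,\sigma=0.\tag{4.2}$$

*Proof.* The second assertion follows from the first. By (R1) and the Ricci identity, it suffices to prove that the curvature term $R(\cdot,\cdot)X$ lies in $\mathcal G_L$. This needs an argument, because nothing is assumed about $X$ itself.

Let $\mathcal K_0$ be the $C^\infty(U)$-module generated by the 1-forms $g(R(e_i,e_j)\,\cdot\,,e_l)$, where $(e_i)$ is the frame. Let $\mathcal K_{j+1}$ be generated by $\mathcal K_j$ and its covariant derivatives. Each $\mathcal K_j$ is finitely generated. By the Ricci identity and the Leibniz rule, $\kappa(X)\in\bigcup_{L'}\mathcal G_{L'}$ for all $\kappa\in\mathcal K_j$.

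Put $O_{p,j}=\{x\in U:\dim\mathcal K_j(x)\ge p\}$. We prove the following by descending induction on $p$:
$$\text{for all }j\text{ and all }\kappa\in\mathcal K_j,\quad\kappa(X)\in\mathcal G_L\ \text{ over }O_{p,j}.$$
This is vacuous for $p=n+1$, and the case $p=0$ proves the lemma.

By a finite partition of unity, we may work on an open set where fixed $\kappa_1,\dots,\kappa_p\in\mathcal K_j$ are independent. Let $\Pi$ be the orthogonal projection onto the complement of their span. For $\kappa\in\mathcal K_i$ with $i\ge j$, we have $\Pi\kappa\in\mathcal K_i$ on this set, and
$$\nabla(\Pi\kappa)=\Pi\nabla(\Pi\kappa)+(\nabla\Pi)\Pi\kappa .$$
So the derivatives of $\Pi\kappa$ lie in the ideal generated by the components of $\Pi\mathcal K_{i+1}$.

Let $s$ be the exponent of a representative of $X$, let $\kappa\in\mathcal K_{j+1}$, and put $O=O_{p+1,\,j+1+s}$. Then $\Pi\kappa$ and its derivatives through order $s$ vanish outside $O$. Hence there are cutoffs $\chi_\varepsilon$ supported in $O$ with $\chi_\varepsilon\Pi\kappa\to\Pi\kappa$ in $C^s_{\rm loc}$; see the proof of [H, Theorem 2.3.3].

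By induction, $(\Pi\kappa)(X)\in\mathcal G_L$ over $O$. Apply the membership criterion, with the classical integrals included in the list $z$. It says that certain coefficients $(\Pi\kappa)(X_\gamma)$ of the local expansions vanish over $O$. The distributions $X_\gamma(u)$ have order at most $s$. Using the cutoffs, we see that the same coefficients vanish on the whole set where we work. Thus $(\Pi\kappa)(X)\in\mathcal G_L$ there.

Taking for $\kappa$ the covariant derivatives of the $\kappa_a$, we get
$$\nabla\big(\kappa_a(X)\big)\in\sum_bC^\infty\kappa_b(X)+\mathcal G_L .$$
Suppose the largest order $L'$ of the $\kappa_a(X)$ exceeded $L$. By (R1), one left side would have order $L'+1$, while the right side has order at most $L'$. Hence all $\kappa_a(X)$ lie in $\mathcal G_L$. Each $\kappa\in\mathcal K_j$ is a combination of the $\kappa_a$ and $\Pi\kappa$, so the induction is complete. ∎

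**Lemma 4.2.** *In Lemma 4.1, suppose $\mathbf t=(m,m)$. Then the leading form of $\nabla X$ is $\nabla\Phi$ for a vector-valued form $\Phi$ of type $(m,m)$.*

*Proof.* All arguments are now unconstrained, and the components of $\xi$ are coprime linear forms. So $\hat X$ is a polynomial. It is symmetric in its arguments, linear in each $a_i$, and zero at $a_i=\xi_i$. It is therefore the symbol of a form of order $L-1$, and it is zero if $L=0$. Subtract a representative of this form from $X$ and repeat. ∎

## 5. Equivariant operators

**Lemma 5.1.** *Let $\Phi(\omega)$ be a vector field given by a homogeneous polynomial of degree $m\ge1$ in a finite jet of a closed 2-form $\omega$, with coefficients in $\mathcal S$. Suppose that*
$$\mathcal E(w,\omega):=[w,\Phi(\omega)]-D\Phi(\omega)L_w\omega$$
*vanishes for all local harmonic fields $w$ and all closed $\omega$. Then $\Phi=0$, or $\Phi=c\operatorname{grad}I$ for a Casimir $I$ and some $c\in\mathcal S(N)$.*

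*Proof.* The germs of divergence-free fields $w$ at a point with $\mathcal E(w,\cdot)=0$ form a Lie algebra. Their lowest Taylor terms span a graded Lie algebra of divergence-free polynomial fields. This algebra contains the gradients of all harmonic polynomials.

In particular it contains the constant fields and the symmetric trace-free matrices, and the latter generate $\mathfrak{sl}_n$. The divergence-free homogeneous fields of a given degree form an irreducible $\mathfrak{sl}_n$-module, which contains a nonzero harmonic field. So the graded algebra contains every divergence-free polynomial field. Hence our germs realize all divergence-free jets, and $\mathcal E(w,\cdot)=0$ for every divergence-free $w$.

Take coordinates in which $\mu$ is standard. Equivariance under translations shows that the coefficients of $\Phi$ do not depend on $x$. Expanding them in a basis of $\mathcal C$ and testing in $\mathbf x$, we reduce to constant scalar coefficients. The groups of jets of volume-preserving maps are connected, so $\Phi$ commutes with all volume-preserving germs. In particular, $\Phi(\omega)$ commutes with every field that preserves $\omega$ and $\mu$.

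Let $n=2\nu+1$. Where $\omega^\nu\ne0$, there are coordinates $(p,q,y)$ in which $\omega=\sum dp_i\wedge dq_i$ and $\mu$ is standard. Invariance under translations and linear symplectic maps forces $\Phi=c\,\partial_y$. All such germs are equivalent, so $c$ is a universal constant. Thus $\Phi$ is a multiple of $\operatorname{grad}C$.

Let $n=2\nu$. Where $\rho>0$ and $d\rho\ne0$, there are Darboux coordinates with $p_1=\rho$. Hamiltonians independent of $q_1$ preserve $\omega$ and $\mu$. Commuting with their linear and quadratic members forces $\Phi$ to be $\partial_{q_1}$ times a function of $p_1$. Germs with the same value of $\rho$ are equivalent, so $\Phi=f(\rho)\operatorname{grad}C_2$ for a universal function $f$. By homogeneity, $f(\rho)=c\rho^j$ with $j$ real.

In standard coordinates $y$, take $\omega=y_1\,dy_1\wedge dy_2+dy_3\wedge dy_4+\cdots$. For $y_1>0$, the field $\Phi(\omega)$ is a nonzero multiple of $c\,y_1^j\partial_{y_2}$. It must be polynomial, so $c=0$ or $j$ is a nonnegative integer. Thus $\Phi$ is zero or a multiple of $\operatorname{grad}C_{j+2}$.

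In both cases the identity holds on an open set of jets, hence everywhere. ∎

## 6. Proof of Proposition 3.3

The tensors $\operatorname{Def}\operatorname{grad}I$ have leading forms of distinct types, whose top symbols are nonzero and have constant coefficients. This proves uniqueness.

For existence, work in $\mathcal B$ and put $S=\operatorname{Def}X$. By (3.3), $\partial_tdX=0$ in $\bar{\mathcal B}$. So (4.1) gives $dX=\zeta^0+\zeta$, with $\zeta^0\in\mathcal S$ and $\zeta\in\mathfrak m\mathcal B$. Thus
$$\nabla X=\tfrac12\zeta^0+Z,\qquad Z=S+\tfrac12\zeta,\qquad \partial_t\zeta+2d(i_uS)=0.\tag{6.1}$$

### Step 1. $Z\in\mathfrak m\mathcal B$

Let $\bar S$ be the class of $S$ in $\bar{\mathcal B}$. In type $(1,0)$ and order $1$, equation (6.1) reads
$$T\hat\zeta+2\,\xi\wedge\bar S\xi=0 .$$
By (R2), $\xi\wedge\bar S\xi=0$ on $\Gamma$. So $\bar S(\xi,\xi)$ vanishes on $\Gamma$, and $\bar S$ is a multiple of $g$. It is trace-free, hence zero.

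Now suppose $Z\in\mathcal B^{(m,b)}$. We show that its leading form vanishes after subtracting from $X$ a term $c\operatorname{grad}I$ with $c\in\mathcal S(N)$. Such terms solve (3.3) and do not change $\zeta^0$. Only finitely many types occur in degree $k-1$. So this process ends with $Z=0$, which proves the proposition.

In every case $d(i_uS)\in\mathfrak m^{m+1}\mathcal B$. Hence $\partial_t$ annihilates the leading form of $\zeta$. If $b<m$, that form is zero by (R2). Lemma 4.1 then shows that the top symbol $\hat S$ of $S$ has the form (4.2).

### Step 2. Types with $m\ge2$ and $b<m$

If $b\ge1$ or $n\ge3$, then $\xi\cdot\xi\ne0$ on a dense set of arguments, and $\hat S=0$.

Let $b=0$ and $n=2$, so that $\Gamma$ is a union of two lines. By (4.2), $\hat S$ vanishes unless all its arguments lie on the same line. In $\mathcal B'$ we have $\zeta\in\mathfrak m^{m+1}\mathcal B'$. Taking the top symbol of (6.1) in type $(m+1,0)$ gives
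$$\sum_{i=0}^m(\xi_0+\dots+\xi_m)\wedge\hat S(\text{all arguments but the }i\text{-th})\,\xi_i\ \in\ \operatorname{im}T.\tag{6.2}$$
Take nonzero $\xi_1,\dots,\xi_m$ on one line, with sum $\eta\ne0$, and $\xi_0\ne0$ on the other line. Only the term $i=0$ survives, and it equals $\sigma\,(\eta\cdot\xi_0)\,\xi_0\wedge\eta$. It is independent of $\tau_0$, so $\sigma=0$ by (R2).

We record what this argument shows in every dimension:

**(∗)** *A symbol of type $(m,0)$, with $m\ge2$, that satisfies (4.2) and (6.2) is zero.*

### Step 3. Types $(m,m)$

By Lemma 4.2, the leading form of $Z$ is $\nabla\Phi$. Then $\operatorname{div}\Phi=0$ and $d\,\partial_t\Phi=0$ as forms. Rule (R3) gives $\partial_t\Phi=0$. By (4.1), the coefficients of $\Phi$ lie in $\mathcal S$.

We may therefore regard $\Phi=\Phi(\omega)$ as a divergence-free field with components in $\mathcal B$. There it satisfies $\partial_t\Phi=-D\Phi(\omega)L_u\omega$. We use the identity $2d(i_u\operatorname{Def}\Phi)=d[u,\Phi]+L_\Phi\omega$, which gives
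$$\partial_td\Phi+2d(i_u\operatorname{Def}\Phi)=d\mathcal E(u,\omega)+L_\Phi\omega .$$
Subtract this from (6.1). Since $Z-\nabla\Phi\in\mathfrak m^{m+1}\mathcal B$, we get
$$\partial_t(\zeta-d\Phi)+d\mathcal E(u,\omega)\in\mathcal B^{(m+1,m+1)}.$$

Here $\mathcal E(u,\omega)\in\mathcal B^{(m+1,m)}$. By the injectivity in (R2), $\zeta-d\Phi$ also lies in $\mathcal B^{(m+1,m)}$. The leading form of $d\mathcal E(u,\omega)$ is thus in the image of $\partial_t$. It contains no time derivatives, so it vanishes by (R2).

Also $\mathcal E(u,\omega)=[u,\Phi]+\partial_t\Phi$ is divergence-free. By (R3), its leading form vanishes. This says that $\mathcal E(w,\omega)=0$ for all harmonic $w$ and closed $\omega$. By Lemma 5.1, $\Phi$ is zero or a term $c\operatorname{grad}I$, and we subtract it.

### Step 4. Type $(1,0)$

This case takes longer, because terms such as $\partial_t^2u$ in $X$ are obstructed only at third order. In parts (a)–(d) we work in $\mathcal B'$, where $\zeta\in\mathfrak m^2\mathcal B'$. Let $S_1$ be the leading form of $S$.

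**(a) The form $S_1$ has order at most one.** If it has order $L$, its top symbol is $\sigma(\xi,\tau)\,\xi\otimes\xi$, with $\sigma$ homogeneous of degree $L-1$ in $\xi$. In type $(2,0)$, equation (6.1) gives
$$T\hat\zeta=2(\xi_1\cdot\xi_2)\big(\sigma(\xi_1,\tau_1)-\sigma(\xi_2,\tau_2)\big)\,\xi_1\wedge\xi_2.\tag{6.3}$$
If $L\ne1$, the two terms on the right have different bidegrees in $(\xi_1,\xi_2)$, so each lies in $\operatorname{im}T$. The first is independent of $\tau_2$, and (R2) gives $\sigma=0$.

So we may take $L=1$. Then $\sigma$ is a regular function on the projective quadric. It is therefore constant in $\xi$ on each component $\Gamma_\epsilon$ of $\Gamma\setminus\{0\}$, with value $\sigma_\epsilon(\tau)$. There is one component for $n\ge3$, and there are two, $\Gamma_\pm$, for $n=2$.

Call a pair $(\epsilon,\epsilon')$ **admissible** if $n\ge3$ or $\epsilon\ne\epsilon'$. For admissible pairs, (6.3) gives unique polynomials $\psi_{\epsilon\epsilon'}$ with
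$$\sigma_\epsilon(\tau_1)-\sigma_{\epsilon'}(\tau_2)=T\psi_{\epsilon\epsilon'}(\tau_1,\tau_2).\tag{6.4}$$
They satisfy $\psi_{\epsilon'\epsilon}(\tau_2,\tau_1)=-\psi_{\epsilon\epsilon'}(\tau_1,\tau_2)$.

For $n=2$, write $u=u_++u_-$ with $u_\pm$ along $\Gamma_\pm$. For $n\ge3$, put $u_\epsilon=u$. The fields $w_\alpha=\partial_t^ju_\epsilon$, indexed by $\alpha=(j,\epsilon)$, are closed and divergence-free in $\mathcal B'$. For closed fields $v$ and $w$ we have
$$2d(i_w\nabla v)=d[w,v].\tag{6.5}$$
For $n=2$, the tensor $\nabla u_\pm$ is symmetric with values along $\Gamma_\pm$. Since these lines are null, $[w_\alpha,w_\beta]=0$ when the pair of components is not admissible.

**(b) We have $\nabla\sigma=0$ and $\nabla\psi=0$.** Lift the coefficients of the $\sigma_\epsilon$ to elements $c_\alpha\in\mathcal B'$, and put
$$X^{(1)}=\sum c_\alpha w_\alpha,\qquad S'=S-\sum c_\alpha\nabla w_\alpha .$$
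The leading form of $\nabla(X-X^{(1)})$ has order at most zero. By Lemma 4.1, its symbol is $\xi\otimes y$ for some vector $y$. Hence the order-zero symbol of $S'$ is
$$\nabla\sigma\otimes\xi+\xi\otimes y .$$
It is symmetric and trace-free. So $\nabla\sigma-y$ is parallel to $\xi$, and $(\nabla\sigma+y)\cdot\xi=0$. Therefore $\xi\cdot\nabla\sigma_\epsilon=0$ for $\xi\in\Gamma_\epsilon$.

For $n\ge3$ this gives $\nabla\sigma=0$. For $n=2$, apply $\xi\cdot\nabla$ with $\xi\in\Gamma_{\epsilon'}$ to (6.4). The left side becomes independent of $\tau_2$, so it vanishes by (R2). Again $\nabla\sigma=0$. Injectivity of $T$ now gives $\nabla\psi=0$.

**(c) Choice of lifts.** Call $c\in\mathcal B'$ **good** if $\nabla c\in\mathfrak m\mathcal B'$ and the leading form of $\nabla c$ has order at most zero. The good elements form a vector space stable under $\partial_t$. By (R1), a good element of $\mathfrak m\mathcal B'$ lies in $\mathfrak m^2\mathcal B'$.

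Every $\bar c\in\bar{\mathcal B}$ with $\nabla\bar c=0$ has a good lift. Indeed, take any lift $c$, and suppose the leading form of $\nabla c$ has order $L\ge1$. Since $d\,dc=0$, its top symbol is $\eta\,\xi$, where $\eta$ is regular on $\Gamma\setminus\{0\}$ and homogeneous of degree $L$. Such a function is the restriction of a polynomial. This is clear for $n=2$, and is projective normality of the smooth quadric for $n\ge3$. So $\eta$ is the symbol of a form of order $L-1$. Subtract a representative from $c$ and repeat.

Choose the $c_\alpha$ good. Choose good lifts $r_{\alpha\beta}=-r_{\beta\alpha}$ of the coefficients of the $\psi_{\epsilon\epsilon'}$. Summing over admissible pairs, put
$$X^{(2)}=\tfrac12\sum r_{\alpha\beta}[w_\alpha,w_\beta],\qquad\zeta^{(2)}=\tfrac12\sum r_{\alpha\beta}\,d[w_\alpha,w_\beta].$$
The expression $\partial_t\zeta^{(2)}+\sum c_\alpha\,d[u,w_\alpha]$ is a combination of the $d[w_\alpha,w_\beta]$ with good coefficients. By (6.4), these coefficients lie in $\mathfrak m\mathcal B'$, hence in $\mathfrak m^2\mathcal B'$. Using (6.5), equation (6.1) therefore becomes
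$$\partial_t(\zeta-\zeta^{(2)})+2d(i_uS')+2\sum dc_\alpha\wedge i_u\nabla w_\alpha\in\mathfrak m^4\mathcal B'.\tag{6.6}$$
The last sum lies in $\mathfrak m^3\mathcal B'$, and its leading form has order at most one.

By (b), the type $(1,0)$ form of $S'$ has order at most zero, and its symbol has the form (4.2). Read (6.6) in type $(2,0)$ and repeat the argument of (a) with $L=0$. This gives $S'\in\mathfrak m^2\mathcal B'$. Injectivity of $T$ then gives $\zeta-\zeta^{(2)}\in\mathfrak m^3\mathcal B'$.

**(d) The polynomials $\sigma_\epsilon$ are constant in $\tau$.** Let $S''$ be the type $(2,0)$ form of $S'-\operatorname{Def}X^{(2)}$. It is symmetric and trace-free. By (c),
$$\nabla(X-X^{(1)}-X^{(2)})\in\tfrac12\zeta^0+\mathfrak m^2\mathcal B',$$
and the leading form of this tensor differs from $S''$ only in order zero.

Let $L\ge2$ bound the order of $S''$. By Lemma 4.1, its order-$L$ symbol $\hat S''$ has the form (4.2). The leading form of $\operatorname{Def}X^{(2)}$ has order at most two, with order-two symbol
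$$\psi(\tau_1,\tau_2)\,(\xi_1\cdot\xi_2)\,(\xi_2\otimes\xi_2-\xi_1\otimes\xi_1).\tag{6.7}$$
By (6.6), the order-$L$ symbol of $S'$ satisfies (6.2) with $m=2$. If $L>2$, this symbol is $\hat S''$, which vanishes by (∗). So we may take $L=2$.

Fix an admissible pair and write $\psi=\psi_{\epsilon\epsilon'}$. Choose $e\in\Gamma_\epsilon$ and $f\in\Gamma_{\epsilon'}$ with $e\cdot f=1$. Evaluate (6.2) at $\xi_0=f$ and $\xi_1=\xi_2=se$, with $s\ne0$. The symbol (6.7) contributes
$$2s^3\big(\psi(\tau_1,\tau_0)+\psi(\tau_2,\tau_0)\big)\,e\wedge f .$$
By (4.2), $\hat S''$ vanishes on the pairs $(se,f)$. On the pair $(se,se)$ it is $s^4e\otimes e$ times a factor independent of $s$, so it contributes only a multiple of $s^4$. Comparing powers of $s$ gives
$$\psi(\tau_1,\tau_0)+\psi(\tau_2,\tau_0)\in\operatorname{im}(\partial_t+\tau_0+\tau_1+\tau_2).\tag{6.8}$$

Suppose the larger of the degrees of $\sigma_\epsilon$ and $\sigma_{\epsilon'}$ is $q\ge1$. By (6.4), $\psi$ has degree $q-1$, and its top homogeneous part $\psi^*$ satisfies
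$$(\tau_1+\tau_2)\,\psi^*(\tau_1,\tau_2)=a\big(\tau_1^q-(-\tau_2)^q\big),\qquad a\ne0.$$
By (6.8), $\psi^*(\tau_1,\tau_0)+\psi^*(\tau_2,\tau_0)$ vanishes when $\tau_0+\tau_1+\tau_2=0$. At $(\tau_0,\tau_1,\tau_2)=(-2,1,1)$ this says $2(2^q-1)a=0$, a contradiction.

So the $\sigma_\epsilon$ do not depend on $\tau$. By (6.4) and (R2), they have a common value $c\in\bar{\mathcal B}$. We have shown that $S_1=c\nabla u$ and $\nabla c=0$.

**(e) We have $c\in\mathcal S(N)$.** Return to $\mathcal B$ and take any lift of $c$. Then $\nabla(X-cu)\in\frac12\zeta^0+\mathcal B^{(1,1)}$. By Lemma 4.2, its leading form is $\nabla\Phi$, with $\operatorname{div}\Phi=0$. The type $(1,1)$ form of $\zeta$ is $c\,\omega+d\Phi$. Since $\partial_t\zeta\in\mathfrak m^2\mathcal B$, we get
$$(\partial_tc)\,\omega+d\,\partial_t\Phi=0 .$$
The first term has order zero, so (R3) forces $\partial_t\Phi=0$. Hence $\partial_tc=0$ in $\bar{\mathcal B}$. By (4.1) and $\nabla c=0$, we have $c\in\mathcal S(N)$. Subtracting $cu=c\operatorname{grad}E$ removes the type $(1,0)$ form of $Z$.

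Steps 2–4 cover all types. This proves Proposition 3.3, and with it Theorems 3.1 and 1. ∎

## 7. Proofs of Theorem 2 and the corollaries

*Proof of Theorem 2.* Let $F_k$ be the Taylor terms of $F$ at $0$. For $u\in\mathfrak g$, put $\phi(a,b)=F(au+bB(u))$. Since $B(au)=a^2B(u)$, the first integral condition gives $\partial_b\phi(a,0)=0$ for small $a$. Differentiating $k-1$ times at $a=0$ shows that $F_k$ is a first integral. By Theorem 1, $F_k\in\mathcal C$.

If $u,v\in\mathcal U$ have the same classical integrals, then $F_k(u)=F_k(v)$ for all $k$. So $F(su)=F(sv)$ for small $s$, and by analyticity for $s=1$. The Casimirs are constant on coadjoint orbits, which gives the remaining assertions. ∎

The first paragraph also applies to first integrals that are merely smooth near $0$. Their Taylor series at $0$ are formal series in the classical integrals.

*Proof of Corollary 3.* A generic metric has no Killing fields [E]. By scaling and Moser's theorem [M], we may choose such a metric with volume form $\mu$. It identifies $\Omega^1/d\Omega^0$ with $\mathfrak g$.

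The Taylor terms of an invariant function are invariant, hence are first integrals. By Theorem 1, each is a polynomial $\Psi$ in $E$ and the Casimirs. Its derivative along the coadjoint action of $w\in\mathfrak g$ is $\pm(\partial\Psi/\partial E)\langle B(u),w\rangle$, and this must vanish. Since $B\ne0$ and the classical integrals are algebraically independent, $\Psi$ does not involve $E$. Conclude as in Theorem 2. ∎

*Proof of Corollary 4.* We use the scaling argument familiar from the study of polynomial Lyapunov functionals (compare [DCG]). Since $F$ is bounded below, its degree $k$ is even. The viscous term is linear, so the degree $k+1$ part of $\frac d{dt}F$ is $DF_k(u)B(u)$. Replacing $u$ by $su$ and letting $s\to\infty$ gives $DF_k(u)B(u)\le0$ for all $u$. This polynomial is odd, so it vanishes. Now apply Theorem 1. ∎

## References

[AH] T. Ananyan, M. Hochster, Small subalgebras of polynomial rings and Stillman's conjecture, *J. Amer. Math. Soc.* 33 (2020).

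[AK] V. I. Arnold, B. A. Khesin, *Topological Methods in Hydrodynamics*, Springer, 1998.

[CO] A. F. Cheviakov, M. Oberlack, Generalized Ertel's theorem and infinite hierarchies of conserved quantities for three-dimensional time-dependent Euler and Navier–Stokes equations, *J. Fluid Mech.* 760 (2014).

[DCG] D. Darrow, E. Carlson, D. Goluskin, Quartic Lyapunov functions for global fluid stability, arXiv:2606.18232.

[E] D. G. Ebin, The manifold of Riemannian metrics, *Proc. Sympos. Pure Math.* 15 (1970).

[EPT] A. Enciso, D. Peralta-Salas, F. Torres de Lizaur, Helicity is the only integral invariant of volume-preserving transformations, *Proc. Natl. Acad. Sci. USA* 113 (2016); arXiv:1602.04745.

[ESS] D. Erman, S. V Sam, A. Snowden, Big polynomial rings and Stillman's conjecture, *Invent. Math.* 218 (2019); arXiv:1801.09852.

[H] L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer, 1983.

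[IK] A. Izosimov, B. Khesin, Classification of Casimirs in 2D hydrodynamics, *Mosc. Math. J.* 17 (2017); arXiv:1702.01843.

[IKM] A. Izosimov, B. Khesin, M. Mousavi, Coadjoint orbits of symplectic diffeomorphisms of surfaces and ideal hydrodynamics, *Ann. Inst. Fourier* 66 (2016).

[KPY] B. Khesin, D. Peralta-Salas, C. Yang, The helicity uniqueness conjecture in 3D hydrodynamics, *Trans. Amer. Math. Soc.* 375 (2022); arXiv:2003.06008.

[M] J. Moser, On the volume elements on a manifold, *Trans. Amer. Math. Soc.* 120 (1965).

[O] P. J. Olver, A nonlinear Hamiltonian structure for the Euler equations, *J. Math. Anal. Appl.* 89 (1982).

[S1] D. Serre, Les invariants du premier ordre de l'équation d'Euler en dimension trois, *Physica D* 13 (1984).

[S2] D. Serre, Helicity and other conservation laws in perfect fluid motion, *C. R. Mécanique* 346 (2018).

[Sh] A. Shevyakov, Local conservation laws, symmetries and Hamiltonian structure of three-dimensional incompressible Euler flow, arXiv:2609.23772.
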